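\documentclass[leqno,12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem*{rmks*}{Remarks}
\newtheorem*{swc}{S-W condition}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\ov}{\overline}
\newcommand{\md}[1]{\ ({\rm mod}\,#1)}
\newcommand{\js}[2]{\Bigl(\frac{#1}{#2}\Bigr)}
\newcommand{\sumsum}{\mathop{\sum\sum}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Friedlander--Iwaniec Polynomials at Prime Arguments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

A Gaussian integer $v=a+i\ell$ comes with three rational integers, its two coordinates and its norm, and one may ask that all three be special at once. If $\ell=b^2$ the norm is $a^2+b^4$, and only $O(X^{3/4})$ integers up to $X$ have this shape. The shear $a\mapsto a+c\ell$ permutes these Gaussian integers, so the polynomials
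\begin{equation}\label{1.1}
F_c(x,y)=(x+cy^2)^2+y^4
\end{equation}
all take the same values at integer arguments. At prime arguments each poses its own problem. For odd $c$ there is no congruence obstruction, and $F_c(p_1,p_2)$ is expected to be prime infinitely often.

Fouvry and Iwaniec [FoI] found Gaussian primes with one prime coordinate. Friedlander and Iwaniec [FI2] made the second coordinate almost prime, and this problem motivated their study [FI3] of sums over vanishing determinants. Green and Sawhney [GS] then proved that $p_1^2+4p_2^2$ is prime infinitely often; see [AW] for further linear forms. In all these works the polynomial is a quadratic form, whose values are dense up to logarithms. For the thin sequence $a^2+b^4$, primes were first captured in [FI1]. Heath-Brown and Li [HL] took $b$ prime, and Xiao [X] treated other quadratic forms in $a$ and $b^2$. There the variable $a$ runs over all integers, and the proofs depend on this freedom.

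\smallskip

Our main result is that $F_c(p_1,p_2)$ is prime for infinitely many pairs of primes, for every odd $c$ with at most a bounded number of exceptions. We know of no published example of a polynomial in two variables which has only $O(X^{1-\delta})$ values up to $X$ and takes infinitely many prime values at prime arguments. The exact statements, and what they leave open, are in Section 3.

\smallskip

The proof has two parts. First we show that the primes of [HL] have a positive level of distribution, in the sense of a lower bound, with respect to the congruences
\begin{equation}\label{1.2}
a\equiv\kappa\ell\md q .
\end{equation}
If $wz_1$ and $wz_2$ are prime to $q$ and both satisfy \eqref{1.2}, then the determinant $\Delta=\im\ov z_1z_2$ vanishes modulo $q$. After Cauchy's inequality the class $\kappa$ drops out of the main term, and the average over $q$ becomes essentially
\begin{equation}\label{1.3}
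\sum_q\ \sumsum_{\Delta\equiv0\md q}\beta(z_1)\beta(z_2)\sum_{d|\Delta}\js{z_2/z_1}{d}.
\end{equation}
These are sums of the kind considered in [FI3], twisted by Jacobi symbols. We reach \eqref{1.3} by the large sieve, following [HL], and we treat the symbols by the method of [FI1].

The second part makes a second coordinate prime. We do not insert this condition into the bilinear forms. Instead we consider many coordinates $a-c_j\ell$ together and apply the sieve weights of Maynard [M] and Tao (see [P]). Any two of these coordinates and $b$ are linked by the single equation
\begin{equation}\label{1.4}
p_1-p_2=(c_2-c_1)b^2,
\end{equation}
which yields to the circle method. Hence the number of prime coordinates has a computable variance, and it is large for almost all of the weighted mass. By the first part the norm is prime for a fixed proportion of that mass, so the two events must meet. Second moments with such weights were used by Banks, Freiberg and Maynard [BFM], and by McGrath [Mc] for sums of two squares.

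\section{Some observations about determinants}

Throughout, $X$ is large, $Y=\sqrt X$ and $L=\log X$. The number $A$ is arbitrarily large and $\varepsilon$ is arbitrarily small. The letters $p$, $b$ denote primes, and $\rho(d)$ is the number of roots of $\nu^2+1\equiv0\md d$. We write $(\lambda/n)$ for the Jacobi symbol modulo the odd part of $|n|$. We call $z=r+is$ primitive if $(r,s)=1$, and primary if $z\equiv1\md{2+2i}$.

For primitive $z$ there is $z^*=r^*+is^*$ with $\ov zz^*=\nu+i$, and then $n=|z|^2$ divides $\nu^2+1$. Every pair of integers $n\ge 1$, $\nu$ with $n\mid\nu^2+1$ arises in this way, from a number $z$ which is unique up to units. Taking $|s|\le r$ we have
\[
\frac\nu n=\frac{r^*}r+\frac s{rn}.
\]
The reduced fraction $r^*/r$ determines $r$, and it determines $s$ modulo $r$. This gives the spacing property of [FoI]:
\begin{equation}\label{2.1}
\text{an interval of length $1/N$ contains $O(1)$ fractions $\nu/n$ with $n\asymp N$.}
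\end{equation}

Now let $z_1$, $z_2$ be primitive, and put
\[
n_j=|z_j|^2,\qquad \ov z_1z_2=\Gamma+i\Delta .
\]
Suppose $\Delta\ne0$. There is a unique class $\lambda\md\Delta$ of rational integers with
\begin{equation}\label{2.2}
z_2\equiv\lambda z_1\md\Delta ,
\end{equation}
and it is reduced. Fix a representative $\lambda$ and write $z_2=\lambda z_1+\Delta z_1^*$. Then $\ov z_1z_1^*=\nu+i$ and $z_2/z_1=\lambda+\Delta(\nu+i)/n_1$. The fraction $\nu/n_1$ determines the pair up to a unit, so \eqref{2.1} yields:

\begin{lem}\label{L2.1}
The number of primitive pairs with $n_1,n_2\asymp N$ and with given $\Delta\ne0$ and $\lambda$ is $O(N/|\Delta|)$. It is $O(1)$ if $z_2/z_1$ is also given to within $O(|\Delta|/N)$. In particular, each $\Delta\neq 0$ belongs to $O(N)$ pairs.
\end{lem}

Next suppose that $r_1$, $r_2$ are odd, positive and congruent modulo $8$. Put $r_0=(r_1,r_2)$, $r_j=r_0t_j$ and $\Delta=r_0\Delta_1$, so that $\Delta_1=t_1s_2-t_2s_1$. We have $\lambda\equiv s_2/s_1$ modulo the primes of $r_0$, and $\lambda\equiv t_2/t_1$ modulo the primes of $\Delta_1$. Since $t_1t_2\equiv1\md8$, quadratic reciprocity gives
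\[
\js{t_1t_2}{\Delta_1}=\js{\Delta_1}{t_1t_2}=\js{-t_2s_1}{t_1}\js{t_1s_2}{t_2}=\js{s_1}{t_1}\js{s_2}{t_2}.
\]
If $r_1,r_2$ are both negative we change the signs of $z_1,z_2$. Thus we recover an identity from [FI1, \S17]:

\begin{lem}\label{L2.2}
If $r_1,r_2$ are odd, of the same sign and congruent modulo $8$, then
\[
\js\lambda\Delta=\js{s_1}{r_1}\js{s_2}{r_2}.
\]
\end{lem}

\section{Statement of the theorems}

\begin{thm}
For every $m\ge1$ there is a number $k_0(m)$ with the following property. Any set of $k_0(m)$ odd integers contains distinct $c_1,\dots,c_m$ such that
\[
b,\qquad a^2+b^4,\qquad a-c_1b^2,\ \dots,\ a-c_mb^2
\]
are simultaneously prime for infinitely many pairs $a,b$.
\end{thm}

\begin{cor*}
For all odd integers $c$, with fewer than $k_0(1)$ exceptions, there are infinitely many primes
\[
(p_1+cp_2^2)^2+p_2^4
\]
with $p_1$ and $p_2$ prime.
\end{cor*}

The same tools make many of the polynomials \eqref{1.1} prime together.

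\begin{thm}
Theorem 1 also holds for the numbers $b$ and $(a-c_jb^2)^2+b^4$, $1\le j\le m$.
\end{thm}

Both results rest on the distribution in the classes \eqref{1.2}. Fix a smooth function $\Phi\ge0$, compactly supported in the upper half-plane, with integral $1$. Put $g(\ell)=2b\log b$ if $\ell=b^2$ with $b$ prime, and $g(\ell)=0$ otherwise. For $v=a+i\ell$ let
\begin{equation}\label{3.1}
\fa(v)=\Phi(v/Y)g(\ell).
\end{equation}
The total mass of $\fa$ is asymptotic to $X$. Let $\fa_{q\kappa}$ be the restriction of $\fa$ to \eqref{1.2}. We consider weights
\begin{equation}\label{3.2}
\cW(v)=\sum_{q\le X^\delta}\ \sum_{\substack{\kappa\md q\\ a\equiv\kappa\ell\md q}}\xi(q,\kappa),
\qquad\sum_\kappa|\xi(q,\kappa)|\le C\tau(q)^C,
\end{equation}
where the real coefficients $\xi(q,\kappa)$ vanish unless $q$ is squarefree and $(\kappa^2+1,q)=1$. Put
\[
\cG=\sum_q\sum_\kappa\xi(q,\kappa)\prod_{p|q}\frac1{p-\rho(p)},\qquad
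H=\prod_p\Bigl(1-\frac{\rho(p)}p\Bigr)\Bigl(1-\frac1p\Bigr)^{-1}.
\]

\begin{thm}
There is an absolute constant $\delta>0$ such that, if $\cW$ is given by \eqref{3.2} and is non-negative on the support of $\fa$, then
\begin{equation}\label{3.3}
\sum_{|v|^2\ {\rm prime}}\fa(v)\cW(v)\ge\frac{H\cG X}{10L}+O(XL^{-A}).
\end{equation}
The implied constant depends on $A$, $C$ and $\Phi$.
\end{thm}

\begin{rmks*}
The bound \eqref{3.3} is one tenth of the expected asymptotic. The proof of Theorem 1 gives $X^{3/4-o(1)}$ solutions with $a^2+b^4\ll X$ for arbitrarily large $X$, but no asymptotic formula. It does not name a value of $c$ which works, and it does not settle any prescribed polynomial, such as $4p_1^2+p_2^4$.
\end{rmks*}

We use the recent theorem [O] that no Dirichlet $L$-function vanishes in the half-plane ${\rm Re}\,s>7/8$. By the explicit formula it gives
\begin{equation}\label{3.4}
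\sum_{p\le x}\chi(p)p^{it}\log p=\mathbf 1_{\chi=\chi_0}\frac{x^{1+it}}{1+it}+O(x^{7/8}L^3)
\end{equation}
whenever $x$, $|t|$ and the modulus of $\chi$ are at most $X$. For $x\asymp X^{1/4}$ this saves more than $X^{1/40}$. The other special results which we need are stated where they are used. For the large sieve, the fundamental lemma and the linear sieve see [FI4].

\section{Linear forms}

Let $q\le X$, $(d,q)=1$ and $\nu^2+1\equiv0\md d$. Let $\nu'\md{dq}$ be congruent to $\nu$ modulo $d$ and to $\kappa$ modulo $q$. Poisson's formula in $a$ gives
\[
\sum_{a\equiv\nu\ell\md d}\fa_{q\kappa}(v)
=\frac Y{dq}\sum_h\sum_\ell g(\ell)\,e\Bigl(\frac{h\ell\nu'}{dq}\Bigr)\int\Phi\Bigl(t+\frac{i\ell}Y\Bigr)e\Bigl(-\frac{hYt}{dq}\Bigr)dt .
\]
By \eqref{3.4} the term $h=0$ is $(1+O(X^{-1/40}))X/dq$. For $d\asymp D$ the terms with $|h|>M=qDX^\varepsilon/Y$ are negligible. In the others we change $t$ into $t/h$. Their sum is then
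\[
\ll\frac Y{Dq}\int_{|t|\ll M}\Bigl|\sum_nx_n(t)\,e\Bigl(\frac{n\nu'}{dq}\Bigr)\Bigr|dt,\qquad
x_n(t)=\sum_{\substack{h\ell=n\\0<|h|\le M}}\frac{g(\ell)}{|h|}\Phi\Bigl(\frac th+\frac{i\ell}Y\Bigr).
\]
Here $n\ll qDX^\varepsilon$ and $\sum|x_n(t)|^2\ll X^{3/4+\varepsilon}(1+|t|)^{-1}$.

There are $O(D)$ points $\nu'/dq$ modulo $1$. Multiplying them by $q$ and using \eqref{2.1}, we see that $O(1)$ of them lie in any interval of length $1/qD$. By Cauchy's inequality and the large sieve, the sum over $d,\nu$ is
\[
\ll\frac Y{Dq}\,D^{1/2}(qD)^{1/2}M^{1/2}X^{3/8+\varepsilon}\ll D^{1/2}X^{5/8+\varepsilon}.
\]
We have proved:

\begin{lem}\label{L4.1}
For $D,q\le X$ and any $\kappa$,
\[
\sum_{\substack{d\le D\\(d,q)=1}}\ \sum_{\nu^2+1\equiv0\md d}\Bigl|\sum_{a\equiv\nu\ell\md d}\fa_{q\kappa}(v)-\frac X{dq}\Bigr|\ll D^{1/2}X^{5/8+\varepsilon}+X^{0.98}.
\]
\end{lem}

\section{From bilinear forms to determinant sums}

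Let $\eta>0$ be a small absolute constant, to be chosen in Section 7, and put $y=X^\eta$. For primary primitive $z$ with $X^{0.3}<|z|^2\le X^{0.499}$ define
\begin{equation}\label{5.1}
\beta(z)=\mathbf 1(|z|^2\text{ is prime})-\frac{\mathbf 1(|z|^2\text{ has no prime factor}\le y)}{u\,\omega(u)},
\end{equation}
where $u=\log|z|^2/\log y$ and $\omega$ is Buchstab's function. Put $\beta(z)=0$ for other $z$. Thus $|\beta|\le1$. In this section and the next we show that
\begin{equation}\label{5.2}
\sum_{q\le X^\delta}\tau(q)^C\max_{(\kappa^2+1,q)=1}\ \sum_{w\in\mathbb Z[i]}\Bigl|\sum_z\beta(z)\fa_{q\kappa}(wz)\Bigr|\ll XL^{-A}.
\end{equation}
We put $\sigma=10^{-5}$, and take $\delta$ small in terms of $\eta$, $\sigma$ and the constant $\sigma'$ in \eqref{6.4}.

Splitting $\beta$ into $O(L)$ pieces, we may assume that $N<|z|^2\le2N$, that $z$ lies in one class modulo $8$, and that ${\rm Re}\,z$ has one sign. Then $|w|^2\ll X/N$. Choose the worst $\kappa$ for each $q$. By Cauchy's inequality it is enough to prove
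\begin{equation}\label{5.3}
\mathcal D=\sum_{q\le X^\delta}q\sumsum_{z_1,z_2}\beta(z_1)\beta(z_2)\,\mathcal C_q(z_1,z_2)\ll XNL^{-A},
\end{equation}
where
\[
\mathcal C_q(z_1,z_2)=\sum_w\fa_{q\kappa}(wz_1)\fa_{q\kappa}(wz_2).
\]
Write $v_j=wz_j=a_j+i\ell_j$. Since $n_1v_2=(\Gamma+i\Delta)v_1$, we have
\begin{equation}\label{5.4}
\Delta a_1=n_1\ell_2-\Gamma\ell_1,\qquad\text{and similarly}\qquad\Delta a_2=\Gamma\ell_2-n_2\ell_1 .
\end{equation}

We first discard some degenerate terms, using $\mathcal C_q\le\mathcal C_1$. If $\Delta=0$ then $z_1=z_2$, and these terms give $O(X^{5/4+\varepsilon})$ for each $q$. Now fix $\ell_1=b_1^2$, $\ell_2=b_2^2$ and $\Delta\ne0$. By \eqref{2.2} we have $\ell_2\equiv\lambda\ell_1\md\Delta$, which allows at most $(\ell_1,\Delta)$ classes $\lambda$. By \eqref{5.4} we have $z_2/z_1=\ell_2/\ell_1+O(|\Delta|/n_1)$. So Lemma \ref{L2.1} shows that, for primitive pairs with norms of any given order of magnitude,
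\begin{equation}\label{5.5}
\sumsum_{0<|\Delta|\le\Delta_0}\mathcal C_1(z_1,z_2)\ll X\Delta_0L^2,
\end{equation}
and that the terms with $b_1=b_2$ give only $O(X^{3/4}\Delta_0L^2)$. This disposes of $|\Delta|\le N^{1-\sigma}$. It also disposes of the terms with $(b_1b_2,\Delta)>1$, because these have $b_1=b_2$. If $z_1\neq z_2$ are not coprime, their greatest common divisor has norm exceeding $y$. We absorb it into $w$, at the cost of a divisor function, and \eqref{5.5} gives $O(X^{1+\varepsilon}N/y)$. For small $\delta$ all these terms contribute $O(X^{1-\delta}N)$ to $\mathcal D$.

\smallskip

Let $z_1,z_2$ be coprime with $|\Delta|>N^{1-\sigma}$. Then $(n_1n_2,\Delta)=1$ by \eqref{2.2}, and $\lambda\equiv\Gamma/n_1\md\Delta$. The linear map $w\mapsto(\ell_1,\ell_2)$ has determinant $\pm\Delta$, so its image is the whole lattice $\ell_2\equiv\lambda\ell_1\md\Delta$.

Suppose that $v_1,v_2$ both satisfy \eqref{1.2}. Then $v_j\equiv(\kappa+i)\ell_j\md q$ is invertible, and $|w|^2\Delta=\im\ov v_1v_2\equiv0\md q$. Hence $q\mid\Delta$. Conversely, if $q\mid\Delta$ then $v_2\equiv\lambda v_1\md q$, so the condition on $v_1$ implies that on $v_2$. By \eqref{5.4}, the lattice condition and the condition on $v_1$ together amount to
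\begin{equation}\label{5.6}
\ell_2\equiv\lambda'\ell_1\md h,\qquad h=q|\Delta|,\quad\lambda'\equiv(\Gamma+\kappa\Delta)/n_1\md h .
\end{equation}
Note that $\lambda'\equiv\lambda\md\Delta$, that $8\mid\Delta$ and that $\lambda\equiv1\md8$. Since $h$ and $\Delta$ have the same prime factors,
\begin{equation}\label{5.7}
\varphi(h)=q\varphi(|\Delta|),\qquad
\sum_{\substack{\chi\md h\\\chi^2=\chi_0}}\chi(\lambda')=4\sideset{}{^\flat}\sum_{d|\Delta}\js\lambda d,
\end{equation}
where $\flat$ restricts $d$ to odd squarefree numbers. Neither expression depends on $\kappa$.

By \eqref{5.4} the weight $\Phi(v_1/Y)\Phi(v_2/Y)$ is a function of $\ell_1/Y$, $\ell_2/Y$ whose derivatives of order $j$ are $O(N^{j\sigma})$. By Mellin inversion it equals
\[
\phi(\ell_1/Y)\phi(\ell_2/Y)\iint\Psi(t_1,t_2)\ell_1^{it_1}\ell_2^{it_2}\,dt_1dt_2 .
\]
Here $\phi$ is a fixed smooth function compactly supported in $(0,\infty)$, $\Psi\ll1$, and the integral outside $|t_1|,|t_2|\le N^{2\sigma}$ is negligible. Put
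\[
S(\chi,t)=\sum_\ell g(\ell)\phi(\ell/Y)\chi(\ell)\ell^{it},\qquad I(t)=\int\phi(\ell/Y)\ell^{it}d\ell .
\]
We detect \eqref{5.6} by characters and replace $S(\chi,t)$ by $I(t)$ when $\chi$ is real. Since $d\ell_1d\ell_2=|\Delta|\,dw$, where $dw$ is area, \eqref{5.7} shows that the main term of $q\,\mathcal C_q(z_1,z_2)$ is
\begin{equation}\label{5.8}
\frac{4|\Delta|}{\varphi(|\Delta|)}\sideset{}{^\flat}\sum_{d|\Delta}\js\lambda d\int_{\mathbb C}\Phi(wz_1/Y)\Phi(wz_2/Y)\,dw .
\end{equation}
The error in $\mathcal C_q$ is bounded by the integral over $t_1,t_2$ of $|E(h,\lambda')|$, where
\[
E(h,\lambda')=\frac1{\varphi(h)}\sum_{\chi\md h}\chi(\lambda')\Bigl(S(\chi,t_1)S(\ov\chi,t_2)-\mathbf 1_{\chi^2=\chi_0}I(t_1)I(t_2)\Bigr).
\]

We estimate the sum of $|E(h,\lambda')|^2$ over all $h\le X^{0.4992}$ and all reduced classes $\lambda'$, using orthogonality. Let $\psi\md{h^*}$ be the primitive character which induces $\chi^2$. Up to $O(X^{1/4}L)$, the sum $S(\chi,t)$ is a sum of $\psi(b)$ over primes $b\asymp X^{1/4}$ with coefficients $O(X^{1/4}L)$. Each $\psi$ comes from $O(X^\varepsilon)$ characters to a given modulus $h$, so its total weight is $O(X^\varepsilon/h^*)$. By \eqref{3.4} the conductors $h^*\le X^{1/40}$ contribute $O(X^{2-1/20+\varepsilon})$. For $h^*\asymp Q>X^{1/40}$ we apply the large sieve to $S(\chi,t_j)^2$, a sum of length $O(Y)$, and get $O(X^\varepsilon Q^{-1}(Q^2+Y)Y^3)$. Therefore
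\begin{equation}\label{5.9}
\sum_{h\le X^{0.4992}}\ \sideset{}{^*}\sum_{\lambda'\md h}|E(h,\lambda')|^2\ll X^{2-1/2000}.
\end{equation}
For given $q$ there are $O(q^2N^2)$ relevant pairs $h,\lambda'$, and by Lemma \ref{L2.1} each comes from $O(N^\sigma)$ pairs $z_1,z_2$. By Cauchy's inequality the errors for this $q$ total $O(qN^{1+5\sigma}X^{1-1/4000})$, which is admissible.

Finally we restore to the main term the $O(N^2/y+N^{2-\sigma})$ discarded pairs with $\Delta\ne0$. For each of them \eqref{5.8} is $O(X^{1+\varepsilon}/N)$. We arrive at:

\begin{lem}\label{L5.1}
Put $\beta_w(z)=\beta(z)\Phi(wz/Y)$. If $\delta$ is small enough, then
\[
\mathcal D=4\int_{|w|^2\ll X/N}\mathcal T(w)\,dw+O(X^{1-\delta}N),
\]
where
\begin{equation}\label{5.10}
\mathcal T(w)=\sum_{q\le X^\delta}\ \sumsum_{\substack{\Delta\equiv0\md q\\\Delta\ne0}}\beta_w(z_1)\beta_w(z_2)\frac{|\Delta|}{\varphi(|\Delta|)}\sideset{}{^\flat}\sum_{d|\Delta}\js\lambda d .
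\end{equation}
\end{lem}

\section{Estimation of the determinant sums}

We must show that $\mathcal T(w)\ll N^2L^{-A}$. The cancellation comes from the following property of \eqref{5.1}.

\begin{swc}
For every square $\mathcal Q$ and every class $x\md h$ with $h\le L^A$,
\begin{equation}\label{6.1}
\sum_{\substack{z\in\mathcal Q\\z\equiv x\md h}}\beta(z)\ll NL^{-A},\qquad
\sum_{\substack{z\in\mathcal Q\\z\equiv x\md h}}\beta(z)\js sr\ll NL^{-A}.
\end{equation}
\end{swc}

\begin{proof}
Put $[z]=i^{(r-1)/2}(s/r)$. Approximate the region by polar boxes, and detect the argument and the residue class by characters. It then suffices to sum \eqref{5.1}, multiplied by $\psi(z)$ or by $[z]\psi(z)$, over an interval of norms. Here $\psi(z)=\chi(z)(z/|z|)^n$ with $\chi$ modulo $4d$, and $d$, $|n|$ are bounded by a power of $L$.

The numbers $z$ have $O(1/\eta)$ prime factors, each of norm exceeding $y$. Products with repeated or conjugate factors number $O(N/y)$. In the first case we apply the Siegel--Walfisz theorem for Hecke characters [Mi] to the prime factors. If $\psi$ is non-trivial on primary numbers, both terms of \eqref{5.1} give $O(NL^{-A})$. If it is trivial, their main terms cancel. Indeed, at norm $t=y^u$ the products of primes exceeding $y$ have density
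\[
\frac1{\log y}\sum_{j\ge1}\frac1{j!}\int\limits_{\substack{u_1+\dots+u_j=u\\u_i\ge1}}\frac{du_1\cdots du_{j-1}}{u_1\cdots u_j}=\frac{\omega(u)}{\log y}=\frac{u\,\omega(u)}{\log t}.
\]
In the second case we use two estimates of [FI1], namely Theorem $2^\psi$, and Proposition 21.3 with Lemma 20.1. For primary variables, primes $\pi$ and bounded coefficients they give
\begin{align}
\sum_{|\pi|^2\le t}[\pi]\psi(\pi)\log|\pi|^2&\ll d(|n|+1)t^{76/77},\label{6.2}\\
\sum_{|z_1|^2\le N_1}\ \sum_{|z_2|^2\le N_2}\alpha_1(z_1)\alpha_2(z_2)[z_1z_2]&\ll(N_1+N_2)^{1/12}(N_1N_2)^{11/12+\varepsilon}.\label{6.3}
\end{align}
The first covers prime $z$. A product of $j\ge2$ distinct primes is, in $j$ ways, a prime times a product of $j-1$ primes. After partial summation and separation of the norms by Perron's formula, \eqref{6.3} saves $y^{1/13}$ for these.
\end{proof}

Let $T=L^B$, where $B$ is large in terms of $A$. By Lemma \ref{L2.1}, the sum of $\tau(\Delta)^5$ over all pairs with $\Delta\ne0$ is $O(N^2L^{O(1)})$. If $\Delta$ is confined to a set of $O(NL/T)$ integers, Cauchy's inequality improves this to $O(N^2L^{O(1)}T^{-1/2})$. So such sets of determinants are negligible. In \eqref{5.10} we write
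\[
\frac{|\Delta|}{\varphi(|\Delta|)}=\sum_{f|\Delta}\frac{\mu^2(f)}{\varphi(f)}
\]
and drop the terms $f>T$, at a cost of $O(N^2L^{O(1)}/T)$. We divide the sum over $d$ into three ranges.

\smallskip

\emph{The middle range $N^{2\sigma}<d\le N^{1-\sigma}$.} Proposition 14.1 of [FI1], summed over dyadic boxes, gives a constant $0<\sigma'\le\sigma$ such that
\begin{equation}\label{6.4}
\sum_{\substack{N^\sigma<d\le N^{1-\sigma}\\d\ {\rm odd}}}\ \sum_{x\md d}\Bigl|\sumsum_{s\equiv xr\md d}\alpha_{rs}\js rd\Bigr|^2\ll N^{2-\sigma'}
\end{equation}
for all bounded $\alpha_{rs}$ supported on $0<|r|,|s|\le\sqrt{2N}$ with $(r,2s)=1$. (It is proved there by switching and enlarging moduli, the devices also used in [FI3].)

Fix $q$, $f$ and the classes of $z_1,z_2$ modulo $[q,f]$. There are $O(X^{6\delta})$ choices. Put $d=d_0d_1$ with $d_0=(r_1,d)=(r_2,d)$. Then $d\mid\Delta$ means that $s_1/r_1\equiv s_2/r_2\md{d_1}$, and
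\[
\js\lambda d=\js{s_1s_2}{d_0}\js{r_1r_2}{d_1}.
\]
For $d_0>N^{\sigma'/2}$ we use the trivial bound $O(N^{2+\varepsilon}d_0^{-2})$. For each smaller $d_0$ we add the diagonal, at a cost of $O(N^{2-\sigma})$, and apply Cauchy's inequality and \eqref{6.4} to the sum over $d_1$. The middle range thus contributes $O(X^{6\delta}N^{2-\sigma'/3})$, which suffices for small $\delta$.

\smallskip

In the other two ranges we cut the plane into squares of side $\sqrt N/T$. On each square $\Phi(wz/Y)$ varies by $O(1/T)$, so it may be replaced by a constant.

\smallskip

\emph{The large range $d>N^{1-\sigma}$.} We switch to $m=|\Delta|/d$. By Lemma \ref{L2.2},
\[
\js\lambda d=\js{s_1}{r_1}\js{s_2}{r_2}\js\lambda m .
\]
The conditions on $m$ are that $m<|\Delta|N^{\sigma-1}$, and that $\Delta/m$ is an odd squarefree integer. In the inequality we replace $\Delta$ by its value at the centres of the two squares. This affects only those $\Delta$ with $m\mid\Delta$ and $|\Delta|=mN^{1-\sigma}+O(N/T)$ for some $m\ll N^\sigma$, and these form a negligible set. We detect the second condition by
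\[
\bigl(1-\mathbf 1_{2m|\Delta}\bigr)\sum_{mt^2|\Delta}\mu(t).
\]
The terms $t>T$ again occur only for a negligible set of $\Delta$.

\smallskip

\emph{The small range $d\le N^{2\sigma}$.} This now has the same form as the large range. In both, once the auxiliary variables are fixed, the only condition linking $z_1,z_2$ is $h\mid\Delta$. Here $h\le N^{3\sigma}$ is the least common multiple of the moduli, and each $h$ arises in $O(\tau(h)^4)$ ways. The remaining symbol $(\lambda/d)$ or $(\lambda/m)$ depends only on $z_1,z_2$ modulo $h$. The diagonal may be added at a cost of $O(N^{1+4\sigma})$.

A primitive class modulo $h$ is linked to at most $h$ classes. By Cauchy's inequality we are therefore left with $O(T^4)$ sums
\begin{equation}\label{6.5}
\sum_{h\le N^{3\sigma}}\tau(h)^4\,h\sum_{x\md h}\Bigl|\sum_{z\equiv x\md h}\alpha(z)\Bigr|^2
=\sum_{h\le N^{3\sigma}}\frac{\tau(h)^4}h\sumsum_{j_1,j_2\md h}\Bigl|\sum_z\alpha(z)e\Bigl(\frac{j_1r+j_2s}h\Bigr)\Bigr|^2,
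\end{equation}
where $\alpha(z)$ is $\beta(z)$ or $\beta(z)(s/r)$ restricted to a square. A point $(j_1/h,j_2/h)$ with exact denominator $h_1$ has total weight $O(L^{16}h_1^{-1/2})$. Distinct points are $N^{-6\sigma}$ apart. By the two-dimensional large sieve, the points with $h_1>T^{10}$ give $O(N^2L^{16}T^{-5})$. By \eqref{6.1}, with a larger value of $A$, the others give no more. Hence $\mathcal T(w)\ll N^2L^{-A}$, and Lemma \ref{L5.1} gives \eqref{5.3}. We conclude:

\begin{lem}\label{L6.1}
The bound \eqref{5.2} holds for all $A$ and $C$, if $\delta$ is small enough in terms of $\eta$.
\end{lem}

\section{Sifting for primes}

We now prove Theorem 3 by a comparison argument in the manner of [H]. We may suppose that $\cG>0$. The imprimitive $v$ have $b\mid a$ and carry mass $O(X^{3/4+\varepsilon})$, so we include or omit them freely. Put
\[
y_0=\exp\sqrt L,\qquad V(t)=\prod_{p\le t}\Bigl(1-\frac{\rho(p)}p\Bigr)\sim\frac{He^{-\gamma}}{\log t}.
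\]
If $n$ has no prime factor $\le y_0$, let $\cA(n)$ be the sum of $\fa(v)\cW(v)$ over primitive $v$ of norm $n$. Otherwise let $\cA(n)=0$. Thus $\cA(n)\ge0$.

Let $d\le X^{0.749}$ have no prime factor $\le y_0$. For each $q,\kappa$ with $(d,q)=1$, we sift the norms divisible by $d$ in the sequence $\fa_{q\kappa}$ by the primes $p\le y_0$, $p\nmid q$. Primes dividing $q$ do not divide these norms. The fundamental lemma with level $X^{0.0001}$ gives the main term
\[
\frac{\rho(d)}dXV(y_0)\prod_{p|q}\frac1{p-\rho(p)}\ \bigl(1+O(\exp(-L^{1/3}))\bigr).
\]
By Lemma \ref{L4.1} the remainders, summed over $d$, are $O(X^{0.9996})$. If $(d,q)>1$ the sum is empty, and the corresponding main terms are negligible because $(d,q)>y_0$. Summing over $q$ and $\kappa$ we obtain
\begin{equation}\label{7.1}
\sum_d\Bigl|\sum_{n\equiv0\md d}\cA(n)-\frac{\rho(d)}d\cG XV(y_0)\Bigr|\ll XL^{-A}.
\end{equation}

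Let $S_m(t)$ be the sum of $\cA(mn)$ over $n$ with no prime factor $\le t$. Then
\begin{equation}\label{7.2}
\sum_p\cA(p)\ge S_1(X^{0.3})-\sum_{X^{0.3}<p\le X^{0.499}}S_p(X^{0.3})-\sum_{X^{0.499}<p\ll Y}S_p(X^{0.2}).
\end{equation}
We measure these terms in units of $H\cG X/L$, omitting errors $O(XL^{-A})$. By \eqref{7.1} and the linear sieve, the first term is at least
\[
\frac2{0.749}\log\Bigl(\frac{0.749}{0.3}-1\Bigr)+o(1)>1.076,
\]
and the last sum is at most
\[
\frac2{0.249}\log\frac{500}{499}+o(1)<0.017 .
\]

The middle sum is the sum of $\cA(mp)$, where $m$ has no prime factor $\le X^{0.3}$. A primitive $v$ of odd norm $mn$ has exactly one primary divisor of norm $n$. So Lemma \ref{L6.1} allows us to replace the primes $p$ by the second term of \eqref{5.1}. The result is at most
\[
(1+o(1))\sum_{Y<m\ll X^{0.7}}\frac{S_m(y)}{u_m\,\omega(u_m)},\qquad u_m=\frac{\log(X/m)}{\log y},
\]
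with the same restriction on $m$. We bound $S_m(y)$ by the linear sieve with level $X^{0.04}$, which \eqref{7.1} permits. As $\eta\to0$, the upper bound function of the sieve tends to $1$ and $\omega(u_m)$ tends to $e^{-\gamma}$. We fix $\eta$ so small that the middle sum is at most
\[
1.01\sum_m\frac{\rho(m)}m\frac L{\log(X/m)} .
\]
Here $m$ has one or two prime factors, so the sum over $m$ tends to
\[
\int_{0.5}^{0.7}\frac{dt}{t(1-t)}+\int_{0.6}^{0.7}\frac{\log(t/0.3-1)}{t(1-t)}dt
\le\log\frac73+\frac1{0.21}\int_{0.6}^{0.7}\frac{t-0.6}{0.3}dt<0.927 .
\]
Since $1.076-0.017-1.01\cdot0.927>0.1$, Theorem 3 follows.

\section{One or two prime coordinates}

Let $\vartheta(n)=\log n$ for prime $n$, and $\vartheta(n)=0$ otherwise. Fix distinct odd $c,c'$, and suppose that $a>c\ell$ and $a>c'\ell$ on the support of $\Phi$. Let $q\le X^{1/5}$ be squarefree and divisible by the prime factors of $t=c-c'$. Let $(\kappa-c)(\kappa-c')$ be prime to $q$. In this section $\kappa^2+1$ need not be prime to $q$.

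The sums of $\fa_{q\kappa}(v)$ and of $\fa_{q\kappa}(v)\vartheta(a-c\ell)$ are evaluated by summing over $a$ and then over $\ell$, using \eqref{3.4}. With two prime coordinates we apply the circle method to \eqref{1.4}. Put $x=a-c\ell$, so that $a-c'\ell=x+t\ell$. Fix $\ell$ modulo $q$; this puts $x$ in a fixed reduced class. After a Fourier expansion of $\Phi$ in $x/Y$ and $\ell/Y$, the sum takes the form
\[
\int_0^1S_1(\alpha)S_2(t\alpha)S_3(-\alpha)\,d\alpha .
\]
Here $S_1,S_3$ are smoothly weighted exponential sums with coefficients $\vartheta$, and $S_2$ is one with coefficients $g$. All have length $O(Y)$, and $S_1,S_2$ are restricted to classes modulo $q$.

Let $P=X^{1/1000}$. As major arcs take $|\alpha-j/r|\le P/Y$ with $r\le|t|qP$. If $\alpha$ is outside these arcs, then by Dirichlet's theorem each number $\alpha'=t\alpha+j'/q$ is within $r^{-2}$ of a reduced fraction with denominator $P<r\le Y/P$. For such $\alpha'$ and $r$, Ghosh [G] proved that
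\[
\sum_{n\le U}\Lambda(n)e(\alpha'n^2)\ll U^{1+\varepsilon}\bigl(r^{-1}+U^{-1/2}+rU^{-2}\bigr)^{1/4}.
\]
Hence $S_2(t\alpha)\ll YP^{-1/5}$. By Parseval's identity the minor arcs give $O(XP^{-1/6})$.

On the major arcs we split the three sums into classes modulo $qr$ and insert \eqref{3.4}, with a total error $O(q^{O(1)}P^5X^{1-1/40})$. What remains is the singular integral times the truncated singular series. The $r$th term of the series is $O(q^{O(1)}r^{-4/3})$, since each of its $\varphi(r)$ summands is a product of two normalized Ramanujan sums and one normalized quadratic Gauss sum. So the series may be completed, and it is then the product of the local densities. At $p\nmid q$, given units $x$ and $\ell$, the number $x+t\ell$ is a unit with probability $(p-2)/(p-1)$. The density is thus $p(p-2)/(p-1)^2$. At $p\mid q$, after summing over the classes of $\ell$, it is $p/(p-1)^2$. This gives:

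\begin{lem}\label{L8.1}
Under the above assumptions we have
\begin{gather*}
\sum_v\fa_{q\kappa}(v)=\frac Xq+E_0,\qquad
\sum_v\fa_{q\kappa}(v)\vartheta(a-c\ell)=\frac X{\varphi(q)}+E_1,\\
\sum_v\fa_{q\kappa}(v)\vartheta(a-c\ell)\vartheta(a-c'\ell)=\frac{qX}{\varphi(q)^2}\prod_{p\nmid q}\Bigl(1-\frac1{(p-1)^2}\Bigr)+E_2,
\end{gather*}
where $E_j\ll q^{C_0}X^{1-1/6000}$ and $C_0$ is an absolute constant.
\end{lem}

\section{A second moment and completing the proofs}

Put $R=X^\theta$, where $\theta>0$ is an absolute constant with $5\theta\le\delta$ and $5\theta(C_0+2)<1/6000$. Let $W$ be the product of the primes up to $\log\log\log X$, and put
\[
K=\frac{\varphi(W)}W\log R .
\]
We need a slight extension of [P, Lemma 4.1]. Let $G$ be smooth and compactly supported on $[0,\infty)^n$, and put
\[
\lambda_{\mathbf d}=\mu(d_1)\cdots\mu(d_n)\,G\Bigl(\frac{\log d_1}{\log R},\dots,\frac{\log d_n}{\log R}\Bigr).
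\]
Let each $g_j$ be multiplicative, with $g_j(p)=1/p+O(p^{-2})$ for all $p$, or $g_j(p)=\rho(p)/p+O(p^{-2})$ for all $p$. Then
\begin{equation}\label{9.1}
\sum_{\mathbf d,\mathbf d'}\lambda_{\mathbf d}\lambda_{\mathbf d'}\prod_jg_j([d_j,d_j'])=K^{-n}\Bigl(\int(\partial_1\cdots\partial_nG)^2+o(1)\Bigr),
\end{equation}
where $W$ and the numbers $[d_j,d_j']$ are required to be pairwise coprime. To see this, write $G(\mathbf t)=\int\hat G(\mathbf x)\exp(-\sum(1+ix_j)t_j)\,d\mathbf x$ with $\hat G$ rapidly decreasing. The sum becomes the integral of $\hat G(\mathbf x)\hat G(\mathbf x')$ against
\[
\prod_{p\nmid W}\Bigl(1-\sum_jg_j(p)\bigl(p^{-s_j}+p^{-s_j'}-p^{-s_j-s_j'}\bigr)\Bigr),\qquad s_j=\frac{1+ix_j}{\log R}.
\]
This product is always $O(L^{O(1)})$. For $|\mathbf x|,|\mathbf x'|\le\sqrt L$ it is
\[
(1+o(1))K^{-n}\prod_j\frac{(1+ix_j)(1+ix_j')}{2+ix_j+ix_j'},
\]
by the pole of $\zeta(s)$. The factors arising from $\rho(p)=1+\chi_4(p)$ are tails of the Euler product of $L(s,\chi_4)$ near $s=1$, and they tend to $1$. Integration gives \eqref{9.1}.

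\smallskip

Next we choose the sieve function. There are smooth, compactly supported functions $h\ge0$ on $[0,\infty)$ with
\[
\int h^2=1,\qquad\int th(t)^2dt\le\tfrac12,
\]
and with $M=\int h$ as large as we please. It is enough to truncate and rescale $1/((t+2)\log(t+2))$. Fix $h$ so that
\[
\mu_0=2\theta M^2\ge\max(30m,\,300/\theta).
\]
Let $0\le\psi\le1$ be smooth, equal to $1$ on $[0,2/3]$ and to $0$ on $[1,\infty)$. Put
\[
f(t_1,\dots,t_k)=\psi(t_1+\dots+t_k)\prod_j\sqrt k\,h(kt_j),\qquad
G(\mathbf t)=\int_{t_1}^\infty\!\cdots\int_{t_k}^\infty f .
\]
Define
\[
J_0=\int f^2,\qquad J_1=\int\Bigl(\int f\,dt_1\Bigr)^2,\qquad J_2=\int\Bigl(\iint f\,dt_1dt_2\Bigr)^2 .
\]
The law of large numbers for the density $h^2$ shows that, as $k\to\infty$,
\begin{equation}\label{9.2}
J_0\to1,\qquad kJ_1\to M^2,\qquad k^2J_2\to M^4 .
\end{equation}
We fix $k$ large in terms of $h$, and so in terms of $m$ alone.

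\smallskip

Take any set of $k_0=2^{2k+2}k$ odd integers. For each odd prime $p\le2k+2$ in turn, delete the least populated class $\kappa\md p$ with $\kappa^2+1\not\equiv0$. Each step removes less than half of what remains. So we can select $c_1,\dots,c_k$ for which there is a class $\kappa_0\md W$ with $(\kappa_0^2+1)\prod(\kappa_0-c_j)$ prime to $W$. Choose $\Phi$ supported where $a>c_j\ell$ for all $j$. Put
\[
n_0=a^2+\ell^2,\qquad n_j=a-c_j\ell\quad(1\le j\le k),
\]
and define
\[
\cW(v)=\mathbf 1_{a\equiv\kappa_0\ell\md W}\Bigl(\sum_{\substack{d_j|n_j\\1\le j\le k}}\lambda_{\mathbf d}\Bigr)^2,\qquad
\mathcal U(v)=\Bigl(\sum_{d_0|n_0}\mu(d_0)G_0\Bigl(\frac{\log d_0}{\log R}\Bigr)\Bigr)^2 .
\]
Here $G_0$ is smooth and supported on $[0,1]$, with $G_0(0)=1$ and $I_0=\int(G_0')^2\le2$. Note that $\mathcal U(v)=1$ when $n_0$ is prime.

Let $X$ be large. On the support of $\fa\cW$ the numbers $n_0,\dots,n_k$ are prime to $W$, and no prime $p\le R$ divides two of them. Opening the squares therefore produces congruences \eqref{1.2} to squarefree moduli $q\le WR^4$. In particular $\cW$ has the form \eqref{3.2} on the support of $\fa$. We evaluate $\cG$ by \eqref{9.1}, and note that $H\prod_{p|W}(p-\rho(p))^{-1}\sim1/\varphi(W)$. With $Z=XW^{-1}K^{-k-1}$, Theorem 3 gives
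\begin{equation}\label{9.3}
\sum_{n_0\ {\rm prime}}\fa\,\cW\,\mathcal U\ge\Bigl(\frac{\theta J_0}{10}+o(1)\Bigr)Z\ge\frac{\theta Z}{11}.
\end{equation}

If $n_j$ is prime then only $d_j=1$ occurs in $\cW$, and $\log n_j\sim L/2$. We apply Lemma \ref{L8.1} and then \eqref{9.1} in $k+1$, $k$ and $k-1$ variables. The densities are $1/p$, $1/(p-1)$ and $1/(p-2)$ respectively, multiplied by $\rho(p)$ for the variable $d_0$. The error terms are negligible by the choice of $\theta$. For distinct $i,j\ge1$ we obtain
\begin{gather*}
\sum_v\fa\,\cW\,\mathcal U\sim I_0J_0Z,\qquad
\sum_{n_j\ {\rm prime}}\fa\,\cW\,\mathcal U\sim2\theta I_0J_1Z,\\
\sum_{n_i,n_j\ {\rm prime}}\fa\,\cW\,\mathcal U\sim4\theta^2I_0J_2Z .
\end{gather*}
Let $\mathcal N(v)$ be the number of primes among $n_1,\dots,n_k$. Then
\[
\sum_v\fa\,\cW\,\mathcal U\,(\mathcal N-\mu_0)^2=I_0Z\Bigl(4\theta^2k(k-1)J_2+(1-2\mu_0)2\theta kJ_1+\mu_0^2J_0+o(1)\Bigr).
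\]
By \eqref{9.2} the bracket tends to $\mu_0$ as $k\to\infty$. So for our large $k$ the sum is at most $3\mu_0Z$, and
\begin{equation}\label{9.4}
\sum_{\mathcal N<\mu_0/2}\fa\,\cW\,\mathcal U\le\frac{12Z}{\mu_0}\le\frac{\theta Z}{25}.
\end{equation}

By \eqref{9.3} and \eqref{9.4}, the points with $n_0$ prime and $\mathcal N\ge m$ carry mass at least $\theta Z/20$. A single point has mass $O(X^{1/4+\varepsilon})$, so there are at least $X^{3/4-o(1)}$ of them. One of the finitely many $m$-element subsets of $\{c_1,\dots,c_k\}$ must account for this many points for arbitrarily large $X$. This proves Theorem 1. The Corollary is the case $m=1$, with $p_1=a-cb^2$ and $p_2=b$.

\smallskip

For Theorem 2 take instead $n_j=(a-c_j\ell)^2+\ell^2$. For each odd $p$, some $\kappa$ has $p\mid(\kappa-c)^2+1$ for at most two fifths of the remaining $c$. So we can again select $c_1,\dots,c_k$ and $\kappa_0$, now with $\prod((\kappa_0-c_j)^2+1)$ prime to $W$. Define $\cW$ as before. By the first formula of Lemma \ref{L8.1}, which holds for every $\kappa$, and by \eqref{9.1}, we have $\sum\fa\cW\sim J_0KZ$. When $n_j$ is prime, $\cW$ equals the non-negative weight obtained by imposing $d_j=1$. After the shear $a\mapsto a-c_j\ell$, which changes only $\Phi$ and the classes $\kappa$, this weight has the form \eqref{3.2}. Theorem 3 and \eqref{9.1} now give
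\[
\sum_v\fa\,\cW\,\mathcal N\ge\Bigl(\frac{\theta kJ_1}{10}+o(1)\Bigr)KZ>m\sum_v\fa\,\cW .
\]
Hence $\mathcal N(v)>m$ for some $v$ in the support of $\fa$, for every large $X$. This proves Theorem 2.

\end{document}
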